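\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathrsfs,esint,hyperref}

\newtheorem*{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
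\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfg}{\mathsf{g}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vn}[1]{{|\kern-0.23ex|\kern-0.23ex|#1|\kern-0.23ex|\kern-0.23ex|}}

\begin{document}
\title{Path-by-path regularisation by noise for singular stochastic PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a singular stochastic PDE with an irregular drift is made well-posed by its own noise. The equations are systems of generalised KPZ type with nondegenerate multiplicative Gaussian noise, understood through regularity structures. They include the multiplicative stochastic heat equation and the generalised KPZ equation with space-time white noise, as well as the three-dimensional generalised parabolic Anderson model, whose noise does not depend on time. For every drift in $\cC^\alpha$ with $\alpha>-1$, and in particular for every bounded measurable drift, we prove local existence, path-by-path uniqueness, and the existence of a locally Lipschitz semiflow. The exceptional null set does not depend on the initial condition or on the other coefficients.
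\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Introduction}

An ordinary differential equation with bounded measurable drift becomes well-posed once Brownian noise is added to it \cite{Zvo74,Ver80}. Davie \cite{Dav07} showed that this holds path by path: for almost every realisation of the noise there is exactly one solution, adapted or not. With multiplicative noise such a statement needs a pathwise solution theory, and these theories are built for smooth coefficients. Dareiotis and Gerencs\'er \cite{DG24} overcame this conflict in finite dimensions, proving path-by-path uniqueness for Young and rough equations with fractional noise and H\"older drift. Another approach is due to Catellier and Duboscq \cite{CD22}, and strong well-posedness with distributional drift was obtained in \cite{DGLL24}.

For stochastic PDEs, the role of rough paths is played by regularity structures \cite{Hai14,BHZ19,CH16,BCCH21}. We study the system
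\begin{equation}\label{eq:main}
(\partial_t-\Delta)u=b(u)+f(u,\nabla u)+\sigma(u)\xi,\qquad u(s_0,\cdot)=u_0,
\end{equation}
on the torus $\T^d$. The unknown $u$ takes values in $\R^n$, the Gaussian noise $\xi$ has $m$ components, and $f$ is at most quadratic in $\nabla u$. This class contains the KPZ equation, Burgers-type systems, the multiplicative stochastic heat equation \cite{HP15}, geometric stochastic heat equations \cite{BGHZ22}, and generalised parabolic Anderson models. The last two terms of \eqref{eq:main} require renormalisation. The standard theory treats them under the assumption that $b$ is regular.

Regularisation by noise for \eqref{eq:main} has mainly been studied for the scalar equation with $d=1$, $f=0$, and space-time white noise, where It\^o calculus is available. Strong well-posedness with measurable drift is due to Gy\"ongy and Pardoux \cite{GP93} for additive noise and to Bally, Gy\"ongy, and Pardoux \cite{BGP94} for multiplicative noise. The range $b\in\cC^\alpha$, $\alpha>-1$, was reached by Athreya, Butkovsky, L\^e, and Mytnik \cite{ABLM24} in the additive case and by Dareiotis, Holland, and L\^e \cite{DHL24} in the multiplicative case. Butkovsky and Mytnik \cite{BM19} proved path-by-path uniqueness for additive noise and bounded drift. Catellier and Harang \cite{CaH21} treat an equation with spatial noise, but regularise it by a second, additive, perturbation.

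We know of no path-by-path result with irregular drift and multiplicative space-time white noise. For systems with singular gradient terms, and for time-independent multiplicative noise, we know of no result in which the equation is regularised by its own noise. The following informal statement covers all these cases. The precise version, Theorem \ref{thm:main}, also allows rougher noises and noises that are correlated in time.

\begin{theorem}
Let $\xi$ be space-time white noise and $d=1$, or spatial white noise and $d=3$. Let $\alpha>-1$ and $b\in\cC^\alpha$. Then almost surely, for all smooth $f$ and $\sigma$ with $\sigma\sigma^\top$ invertible, all $s_0$, and all $u_0\in\bigcap_{\eta<1/2}\cC^\eta$, the renormalised equation \eqref{eq:main} has exactly one maximal solution. It depends on $u_0$ in a locally Lipschitz way.
\end{theorem}

The usual tools do not reach this statement. In \cite{DG24} path-by-path uniqueness is derived, following \cite{Sha16}, from a semiflow built by Kolmogorov's criterion, but here the initial condition ranges over an infinite-dimensional space. Systems have no comparison principle, and spatial noise has no filtration for stochastic sewing. We use instead that every candidate solution is a modelled distribution. On small cubes it is therefore close to a member of one \emph{finite-dimensional} family of random fields, and probability is needed only for that family.

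\subsection{Setup}\label{sec:setup}

\emph{Function spaces.}
We write $z=(t,x)$ and $|z|=|t|^{1/2}\vee\max_i|x_i|$. The degree $|k|$ of a space-time multiindex counts time derivatives twice. Functions on $\R\times\T^d$ are viewed as periodic functions on $\R^{1+d}$. A \emph{test function} $\varphi$ is supported in the unit ball and has $C^2$ norm at most $1$, and $\varphi_z^\lambda$, $\lambda\le1$, is its $L_1$-preserving parabolic rescaling around $z$. The parabolic H\"older spaces are denoted by $\cC^\beta$. All space-time norms are taken over a fixed bounded time interval containing a large neighbourhood of $[0,1]$.

A \emph{cube of size $r$} is a translate $Q$ of $(0,r^2]\times(0,r]^d$. Its centre is $z_Q$, and $\fint_Q$ is the average over $Q$. A \emph{slab} is a set $S=(s_0,s_0+T]\times\R^d$ with $0\le s_0<s_0+T\le1$. A cube of size $r$ is \emph{interior} to $S$ if it lies in $(s_0+r^2,s_0+T]\times\R^d$.

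For a distribution $b$ on $\R^n$, let $b=\sum_Nb_N$, $N\in\{1,2,4,\dots\}$, be its Littlewood--Paley decomposition. For $N\ge2$ the spectrum of $b_N$ lies in $\{N/2\le|\cdot|\le2N\}$. For $\alpha<0$ we set $\|b\|_{\cC^\alpha}=\sup_NN^\alpha\sup|b_N|$, so that $|\nabla^kb_N|\lesssim N^{k-\alpha}\|b\|_{\cC^\alpha}$.

Let $\sG g$ be the space-time convolution of the heat kernel with a distribution $g$ supported in $[0,1]\times\T^d$. As in \cite[Lemmas~5.5 and~7.7]{Hai14}, $\sG g$ differs from $K*g$ by a smooth function, where $K=\sum_\mu K_\mu$ and $\mu$ ranges over $\{1,1/2,1/4,\dots\}$. The $K_\mu$ are smooth, are supported in $\{|z|\le\mu,\ t\ge0\}$, annihilate polynomials up to a fixed high degree, and satisfy $|\partial^kK_\mu|\lesssim\mu^{-d-|k|}$. Moreover $(\partial_t-\Delta)K=\delta_0+R_0$ with $R_0$ smooth and compactly supported.

\emph{Exponents.}
Fix $H\in(0,1/2]$, the regularity of the solution. Fix $\alpha\in(-1,0)$; since the spaces $\cC^\alpha$ are nested, this is no restriction. Set
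\begin{equation}\label{eq:exponents}
0<\kappa\le\frac{1+\alpha}{11},\qquad H_-=(1-\kappa)H,\qquad\eta=(1-2\kappa)H,\qquad\gamma=2-\eta.
\end{equation}
Here $\kappa$ may be as small as we wish, and is chosen so that $H_-$ is irrational.

\emph{Probabilistic setup.}
The components $\xi_1,\dots,\xi_m$ are independent copies of a stationary centred Gaussian distribution on $\R\times\T^d$ with Cameron--Martin space $\cH$. We put $V=K*\xi$ and treat two cases at once.
\begin{itemize}
\item In the \emph{space-time case}, $\sfd$ is the parabolic distance on $\R\times\T^d$, and $\chi$ is a smooth function on $\R^{1+d}$.
\item In the \emph{spatial case}, $d\ge3$, the noise does not depend on $t$, $\sfd(z,z')$ is the distance of $x$ and $x'$ in $\T^d$, and $\chi$ is a smooth function of $x$ only.
\end{itemize}
In both cases $\chi(0)=1$ and $\chi$ is supported in the unit ball. For $\ell\le1/4$, let $\chi_{z,\ell}$ be the periodisation of $\chi$ dilated to scale $\ell$ around $z$. Thus $\chi_{z,\ell}(z)=1$, and $\chi_{z,\ell}$ is supported in $\{\sfd(z,\cdot)\le\ell\}$.

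\emph{Regularity structure.}
We follow the notation of \cite{Hai14}. Let $\sT$ be the regularity structure associated with \eqref{eq:main} in \cite{BHZ19}. It has noise symbols $\Xi_j$ of degree $H_--2$, an integration map $\cI$, spatial derivatives $\sD_i$, and $\cI_i=\sD_i\cI$. A model $Z=(\Pi,\Gamma)$ is \emph{admissible} if it realises $K$ and $\Pi_z(X^k\tau)=(\cdot-z)^k\Pi_z\tau$. We write $|U|_\tau$ for the size of the coefficient of $\tau$ in $U$.

Let $\cD^{\gamma,\eta}(S)$ be the space of modelled distributions on $S$, weighted at $t=s_0$, with values in the sector spanned by polynomials and symbols $\cI(\tau)$. On an interior cube of size $\lambda$, its norm $\vn{U}$ gives the bounds
\begin{equation}\label{eq:weighted}
|U(z)|_\tau\lesssim\vn{U}\lambda^{(\eta-|\tau|)\wedge0},\qquad
|U(z')-\Gamma_{z'z}U(z)|_\tau\lesssim\vn{U}\lambda^{\eta-\gamma}|z-z'|^{\gamma-|\tau|}.
\end{equation}
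The coefficient of $\bone$ in $U$ is denoted by $u$, and $\|u\|_{\cC^\eta(S)}\lesssim\vn{U}$. We let
\[
F(U)=f(U,\sD U)+\sigma(U)\Xi,
\]
truncated at the degree $\gamma+H_--2=\kappa H>0$. The abstract heat operator is $\cP$, the reconstruction operator is $\cR$, and $\cL\rho=\rho\bone+\nabla\rho\cdot X$ is the Taylor lift. With $\bone_+=\bone_{\{t>s_0\}}$, the equation with a \emph{given} drift contribution $\rho\in\cC^\gamma$, vanishing for $t\le s_0$, is
\begin{equation}\label{eq:forced}
U=\cP\big(\bone_+F(U)\big)+\cL\big(\rho+e^{(t-s_0)\Delta}u_0\big).
\end{equation}
The standard facts about this equation are recalled in Appendix \ref{app}.

Let $\cB_2$ be the set of symbols $\cI(\Xi_i\cI(\Xi_j))$ and $\cI(\cI_k(\Xi_i)\cI_l(\Xi_j))$. They have degree $2H_-<1$. Put
\[
\cB=\{\bone,X_1,\dots,X_d,\cI(\Xi_1),\dots,\cI(\Xi_m)\}\cup\cB_2.
\]

\emph{Conventions.}
The notation $\lesssim$ hides constants whose dependence is stated, or is fixed at the beginning of the section. Vector-valued estimates are understood componentwise.

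\subsection{Main results}

\begin{assumption}[$\mathbf A_{\mathrm{noise}}$]
(i) $\|\xi_j(\varphi_z^\lambda)\|_{L_2(\Omega)}\lesssim\lambda^{H-2}$, uniformly in $\varphi,z,\lambda$.

(ii) $\|(\partial_t-\Delta)\chi_{z,\ell}\|_{\cH}\lesssim\ell^{-H}$, uniformly in $z$ and $\ell\le1/4$.

(iii) The BPHZ lifts of the mollifications $\xi^\eps$ converge, in $L_q(\Omega)$ for all $q<\infty$, to an admissible model, called the BPHZ model.
\end{assumption}

\begin{assumption}[$\mathbf A_{\mathrm{coeff}}$]
The maps $f$ and $\sigma$ are smooth, $f$ is a polynomial of degree at most $2$ in its second argument, and $\sigma\sigma^\top(y)$ is invertible for every $y\in\R^n$.
\end{assumption}

Part (i) of $\mathbf A_{\mathrm{noise}}$ implies $\|V(z)-V(z')\|_{L_2(\Omega)}\lesssim\sfd(z,z')^H$. It also implies the reverse inequality in (ii), because $|h(\varphi_z^\ell)|\le\|h\|_\cH\|\xi_1(\varphi_z^\ell)\|_{L_2(\Omega)}$. Part (ii) is a form of local nondeterminism.

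For space-time white noise with $d=1$ and spatial white noise with $d=3$, parts (i) and (ii) hold with $H=1/2$ by scaling, and (iii) is the BPHZ theorem \cite{CH16,HS24}. In the second example the model does not depend on time, and that theorem is applied on $\T^3$ with the kernel $\int K\,dt$. By Plancherel's identity, (i) and (ii) also hold for any space-time noise with spectral density comparable to $(1+|k|)^{2-2H-d}$, where $|k|$ is the parabolic norm.

Let $\Omega_0$ be the event of full probability on which the BPHZ model is defined. Let $\bV_z$ be the vector of its components $\Pi_z\tau$, $\tau\in\cB_2$. Since $K$ annihilates constants, the entries of $\bV_z(z')$ are the limits of
\begin{equation}\label{eq:second}
K*\big(\xi_i^\eps\,(V_j^\eps-V_j^\eps(z))\big)\Big|_z^{z'},\qquad K*\big(\partial_kV_i^\eps\,\partial_lV_j^\eps\big)\Big|_z^{z'}.
\end{equation}
For $\omega\in\Omega_0$, a \emph{lift of $\xi(\omega)$} is any admissible model that agrees with the BPHZ model on the symbols $\Xi_j$ and on $\cB_2$. Every finite change of the renormalisation constants gives a lift.

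\begin{definition}\label{def:soln}
Fix a lift, a slab $S$, and $u_0\in\cC^\eta(\T^d)$. We call $U\in\cD^{\gamma,\eta}(S)$ a \emph{solution} of \eqref{eq:main} if it satisfies \eqref{eq:forced} for some $\rho\in\cC^\gamma$ vanishing for $t\le s_0$, and
\begin{equation}\label{eq:drift}
\rho=\sum_N\sG\big(\bone_Sb_N(u)\big)\qquad\text{pointwise on }S.
\end{equation}
\end{definition}

If $b$ is bounded and continuous, \eqref{eq:drift} says that $\rho=\sG(\bone_Sb(u))$. If $b$ is smooth as well, this is the usual notion of solution.

\begin{theorem}\label{thm:main}
Assume $\mathbf A_{\mathrm{noise}}$ and let $b\in\cC^\alpha$, $\alpha>-1$. There is an event $\widehat\Omega\subset\Omega_0$ of full probability such that the following holds for every $\omega\in\widehat\Omega$, every lift of $\xi(\omega)$, and all $f,\sigma$ satisfying $\mathbf A_{\mathrm{coeff}}$.
\begin{enumerate}[(i)]
\item For every $R$ there is $T_1>0$ such that a solution exists on each slab with $T\le T_1$, for each $u_0$ with $\|u_0\|_{\cC^\eta}\le R$. The map $u_0\mapsto u$ is Lipschitz from this ball to $\cC^\eta(S)$.
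\item On any slab, two solutions with the same initial condition coincide.
\item If a sequence with $\sum_j\|b^j-b\|_{\cC^\alpha}<\infty$ is given, then $\widehat\Omega$ and $T_1$ can be chosen so that (i) and (ii) hold for all $b^j$, and the corresponding solutions in (i) converge to $u$ in $\cC^\eta(S)$.
\item If $b$ is a bounded Borel function, then $\widehat\Omega$ can be chosen so that \eqref{eq:drift} is equivalent to $\rho=\sG(\bone_Sb(u))$ on $S$, where $b(u)$ is the pointwise composition.
\end{enumerate}
\end{theorem}

Solutions can be restarted and concatenated. Hence each $(s_0,u_0)$ has a unique maximal solution, which either reaches time $1$ or blows up in $\cC^\eta$. These solutions form a locally Lipschitz local semiflow on $\cC^\eta(\T^d)$.

The proof has three steps. Section \ref{sec:jets} bounds averages of $b_N$ along second order polynomials in the noise, uniformly over their coefficients. Section \ref{sec:modelled} deduces, deterministically, that $\nabla b(u)$ is a distribution of regularity $-2\eta$ for \emph{every} nondegenerate modelled $u$. This regularity is too low for the difference of two solutions to be estimated within $\sT$. Section \ref{sec:equation} therefore lifts the drift contribution jointly with the noise, and obtains a contraction in the norm of this joint lift.

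Several ingredients have precedents. Averaged fields with a random finite-dimensional parameter go back to \cite{Dav07,CG16}, and were used for stochastic PDEs in \cite{BM19,BHR22}. The moment method under local nondeterminism is classical \cite{Pit78}. A joint lift of the noise and the linearised drift appears, for adapted solutions of rough differential equations, in \cite{DGLL24}. The passage to Borel drifts in Section \ref{sec:borel} follows \cite{Dav07}.

\begin{remark}
After lowering $\alpha$, part (iii) applies to mollifications of $b$. So the solution is an almost sure limit of the usual solutions with smooth drift, and in particular it is a probabilistically strong solution for the BPHZ model. For the scalar equation with $f=0$ and the It\^o model of \cite{HP15}, the approximating solutions are the It\^o solutions.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} is local in time, as it must be, since $f$ may contain a term $u^2$. For the scalar It\^o equation, \cite{DHL24} gives global adapted solutions under weaker assumptions on $\sigma$ and $u_0$. We do not claim that the threshold $-1$ is optimal. For $H<1/2$, power counting suggests that $\alpha>1-1/H$ should suffice. The case $H>1/2$, which contains the two-dimensional parabolic Anderson model, is not treated here.
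\end{remark}

\section{Regularisation estimates}

\subsection{Averaging along jets}\label{sec:jets}

In this subsection constants are deterministic and $(\Pi,\Gamma)$ is the BPHZ model. A \emph{jet} $\sfa$ is a linear combination of the symbols in $\cB$ with coefficients in $\R^n$. We denote these coefficients by $(y,p,A,B)$, so that $A\in\R^{n\times m}$ and
\[
\Pi_z\sfa(z')=y+p(x'-x)+A\big(V(z')-V(z)\big)+B\,\bV_z(z').
\]
The map $\Gamma_{z'z}$ sends jets to jets. It preserves $p$ and $B$, and changes $A$ by a term bilinear in $B$ and $V(z')-V(z)$. On jets, all lifts of $\xi(\omega)$ have the same $\Pi$ and $\Gamma$.

We need one more Gaussian field. Let $(\zeta,L,a)$ range over the triples
\begin{equation}\label{eq:triples}
(\xi_j,K,2)\qquad\text{and}\qquad(\partial_kV_j,\partial_iK,1).
\end{equation}
Then $\zeta\in\cC^{H_--a}$ and $L=\sum_\mu L_\mu$, where $L_\mu$ is of order $\mu^a$ times a test function at scale $\mu$. Set
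\begin{equation}\label{eq:W}
W^{\zeta,L}(v)=\sum_\mu\langle\zeta,L_\mu(\cdot-v)\rangle .
\end{equation}
Up to the factor $\|\zeta\|_{\cC^{H_--a}}$, the $\mu$-th term is bounded by $\mu^{H_-}$ and has Lipschitz constant $\mu^{H_--1}$ with respect to $|\cdot|$. Let $W$ be the vector made of $V$ and all the $W^{\zeta,L}$. It lies in the first Wiener chaos, and its $\cC^{H_-}$ norm has all moments.

A \emph{monomial based at $z$} is a function $P=\Pi_z\tau$ or $P=\Pi_z\tau\,(W_i-W_i(z))$ with $\tau\in\cB$. Its degree $|P|$ is $|\tau|$ or $|\tau|+H_-$, respectively. The variable $P(z')$ lies in the sum of the Wiener chaoses of order at most $3$, and
\begin{equation}\label{eq:monomial}
\|P(z')\|_{L_q(\Omega)}\lesssim|z-z'|^{|P|}\qquad\text{for all }q<\infty.
\end{equation}

The first lemma says that a localised perturbation of the noise moves $V$ much more than it moves $\bV$.

\begin{lemma}\label{lem:derivative}
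Let $Q$ be a cube of size $r\le1$, let $z,z',z_1\in Q$, and let $\ell\le r\wedge1/4$. Let $D_j$ be the Malliavin derivative with respect to $\xi_j$ in the direction $h=(\partial_t-\Delta)\chi_{z_1,\ell}$. Then
\[
D_jV_i=\delta_{ij}\big(\chi_{z_1,\ell}+O(\ell^3)\big),\qquad\|D_j\bV_z(z')\|_{L_2(\Omega)}\lesssim r^H.
\]
\end{lemma}

\begin{proof}
Write $\chi=\chi_{z_1,\ell}$. For $\ell\le\mu\le1$, the part of its support inside a ball of radius $\mu$ can be covered by $O((\mu/\ell)^{d-1})$ balls of radius $\ell$. Indeed, $O(1)$ balls suffice in the space-time case, and $O((\mu/\ell)^2)$ in the spatial case, where $d\ge3$. Hence $\tilde\chi:=K*h=\chi+R_0*\chi$, where $R_0*\chi$ and its derivatives are $O(\ell^3)$. This proves the first claim.

The variables in \eqref{eq:second} lie in a fixed sum of chaoses, so we may differentiate them and pass to the limit. We find that $D_j\bV_z(z')$ is a linear combination of the increments between $z$ and $z'$ of
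\[
K*\big(h\,(V_i-V_i(z))\big),\qquad K*\big((\tilde\chi-\tilde\chi(z))\,\xi_i\big),\qquad K*\big(\partial_k\tilde\chi\,\partial_lV_i\big).
\]
In $L_2(\Omega)$, the term $\tilde\chi(z)(V_i(z')-V_i(z))$ is $O(r^H)$, and the other terms containing $R_0*\chi$ are $O(\ell^3)$. It remains to bound $K*\theta$ at an arbitrary point, where $\theta$ is one of $h(V_i-V_i(z))$, $\chi\xi_i$, and $\partial_k\chi\,\partial_lV_i$.

Each such $\theta$ is supported in the support of $\chi$, where $\sfd(z,\cdot)\lesssim r$. For $\lambda\le\ell$, the $L_2(\Omega)$ norms of $\theta(\varphi_v^\lambda)$ are bounded in the three cases by multiples of $\ell^{-2}r^H$, $\lambda^{H-2}$, and $\ell^{-1}\lambda^{H-1}$. So in all cases
\[
\|\theta(\varphi_v^\lambda)\|_{L_2(\Omega)}\lesssim r^H\ell^{-2}(\lambda/\ell)^{H-2}.
\]
For $\mu\le\ell$ this gives $\|K_\mu*\theta\|_{L_2(\Omega)}\lesssim r^H(\mu/\ell)^H$. For $\mu>\ell$, a partition of unity at scale $\ell$ and the covering above give
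\[
\|K_\mu*\theta\|_{L_2(\Omega)}\lesssim(\mu/\ell)^{d-1}\mu^{-d}\ell^{d+2}\,r^H\ell^{-2}=r^H\ell/\mu.
\]
Summing over $\mu$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $N\ge2$, and let $\phi:\R^n\to[-1,1]$ have spectrum in $\{N/2\le|\cdot|\le2N\}$. Let $Q$ be a cube whose size $r$ satisfies
\begin{equation}\label{eq:range}
(2N)^{-1}\le r^H\le N^{-1/3}.
\end{equation}
Let $\sfa$ be a deterministic jet with $|A|,|B|\le M$ and $AA^\top\succeq M^{-1}\I$, and let $P$ be a monomial based at $z_Q$. Then for every $\eps\in(0,1/6)$ and every even $q$,
\[
\Big\|\fint_Q\phi(\Pi_{z_Q}\sfa)\,P\Big\|_{L_q(\Omega)}\lesssim N^{3\eps}(Nr^H)^{-3}r^{|P|},
\]
with a constant depending only on $M,\eps,q$ and the setup.
\end{lemma}

\begin{proof}
Define $\ell$ by $\ell^H=N^{\eps-1}$. If $\ell>r$, or if $N$ is below a constant, the claim follows from \eqref{eq:monomial}. So assume $\ell\le r\wedge1/4$. With $\Phi=\Pi_{z_Q}\sfa$, the $q$-th moment is the average over $(z_1,\dots,z_q)\in Q^q$ of
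\begin{equation}\label{eq:tuple}
\E\prod_{i=1}^q\phi(\Phi(z_i))P(z_i).
\end{equation}
Put $z_0=z_Q$, and join two of the points $z_0,\dots,z_q$ by an edge if their $\sfd$-distance is at most $\ell$.

Suppose first that none of $z_1,\dots,z_q$ is isolated. Then a spanning forest has at least $q/2$ edges. A $\sfd$-ball of radius $\ell$ occupies a fraction $O((\ell/r)^3)$ of $Q$. We root the component of $z_0$ at $z_0$ and integrate out the leaves one at a time. This shows that such tuples form a fraction $O((\ell/r)^{3q/2})$ of $Q^q$. On them we bound \eqref{eq:tuple} by a multiple of $r^{q|P|}$. Their contribution is admissible because
\[
(\ell/r)^{3/2}\le(\ell/r)^{3H}=N^{3\eps}(Nr^H)^{-3}.
\]

Suppose now that one of the points, say $z_1$, is isolated. We show that \eqref{eq:tuple} is $O(N^{-2q}r^{q|P|})$. This suffices, since $N^{-2}\le(Nr^H)^{-3}$ by \eqref{eq:range}.

Take $h$ from Lemma \ref{lem:derivative} and put $\sfs=\|h\|_\cH^{-1}$, which is comparable to $\ell^H$. Decompose $\xi=\xi^\perp+\sfs\,\sfg\,h$, where $\sfg$ is a standard Gaussian vector in $\R^m$ independent of $\xi^\perp$. Given $\xi^\perp$, the variables $\Phi(z_i)$ and $P(z_i)$ are polynomials in $\sfg$ of degree at most $3$, and $\partial_{\sfg_j}=\sfs D_j$.

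The bump $\chi_{z_1,\ell}$ equals $1$ at $z_1$ and vanishes at all the other $z_i$, including $z_0$. By Lemma \ref{lem:derivative}, the $\sfg$-gradient of $\Phi(z_i)-\delta_{i1}\sfs A\sfg$ therefore has $L_2(\Omega)$ norm $O(\sfs r^H)$. Let $c_i$ be the conditional expectation of this variable given $\xi^\perp$. The Gaussian Poincar\'e inequality and hypercontractivity give
\begin{equation}\label{eq:split}
\Phi(z_i)=c_i+\delta_{i1}\sfs A\sfg+e_i,\qquad N\|e_i\|_{L_{q'}(\Omega)}\lesssim N\sfs r^H\lesssim N^{-1/6}
\end{equation}
for all $q'<\infty$.

Expand $\prod_i\phi(\Phi(z_i))$ in $(e_1,\dots,e_q)$ by Taylor's formula, with remainder of order $k$. By Bernstein's inequality and \eqref{eq:split}, the remainder contributes $O(N^{-k/6}r^{q|P|})$ to \eqref{eq:tuple}. Every other term has the form
\[
\E\big[\partial^\beta\phi(c_1+\sfs A\sfg)\,\Theta\big],\qquad N^{|\beta|}\|\Theta\|_{L_2(\Omega)}\lesssim r^{q|P|},
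\]
where, given $\xi^\perp$, the factor $\Theta$ is a polynomial in $\sfg$ of degree at most $2k+3q$.

By the assumption on the spectrum, $\partial^\beta\phi=\Delta^k\tilde\phi$ with $|\tilde\phi|\lesssim N^{|\beta|-2k}$. The matrix $A$ has a bounded right inverse. So each derivative of $\tilde\phi$ at $c_1+\sfs A\sfg$ is $\sfs^{-1}$ times a bounded combination of derivatives in $\sfg$. We integrate by parts $2k$ times against $\Theta$ and the Gaussian density. Since all norms on polynomials of bounded degree are equivalent, the term is bounded by a multiple of
\[
N^{|\beta|}(N\sfs)^{-2k}\|\Theta\|_{L_2(\Omega)}\lesssim N^{-2k\eps}r^{q|P|}.
\]
It remains to take $k$ large.
\end{proof}

We now make the estimate uniform in the parameters. For $M\in\N$ define
\begin{equation}\label{eq:Lambda}
\Lambda_M(b)=\|b\|_{\cC^\alpha}+\sup\;N^{\alpha-k-\kappa}(Nr^H)^3\,r^{-|P|}\,\Big|\fint_Q\nabla^kb_N(\Pi_{z_Q}\sfa)\,P\Big|.
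\end{equation}
The supremum is over $N\ge2$, over $k\in\{0,1,2\}$, over cubes $Q\subset[0,1]\times\R^d$ whose size $r$ satisfies \eqref{eq:range}, over monomials $P$ based at $z_Q$, and over jets with
\begin{equation}\label{eq:params}
|y|,|A|,|B|\le M,\qquad|p|\le MN^{1/H},\qquad AA^\top\succeq M^{-1}\I.
\end{equation}
Note that $\Lambda_M$ is a random seminorm.

\begin{corollary}\label{cor:Lambda}
For every $M$ one has $\E\Lambda_M(b)\lesssim\|b\|_{\cC^\alpha}$.
\end{corollary}

\begin{proof}
Let $\|b\|_{\cC^\alpha}=1$ and fix $N$. By periodicity, the parameters $(z_Q,r,\sfa)$ range over a finite-dimensional set of diameter polynomial in $N$. The fields $W$ and $\bV$ are H\"older continuous in all their arguments, with norms having all moments. So the expression under the supremum in \eqref{eq:Lambda} is H\"older continuous in the parameters, with a fixed exponent. Its H\"older constant is at most a power of $N$ times an integrable random variable that does not depend on $N$.

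Consequently there is a deterministic net of at most $C N^{C}$ parameters such that restricting the supremum to the net changes it by $O(N^{-1})$ in $L_1(\Omega)$. By Lemma \ref{lem:moments}, the maximum over the net has $L_q(\Omega)$ norm $O(N^{C/q+3\eps-\kappa})$. Choose $q$ and $\eps$ with $C/q+3\eps<\kappa$, and sum over the dyadic numbers $N$.
\end{proof}

\subsection{Averaging along modelled distributions}\label{sec:modelled}

The rest of the argument is deterministic. We fix $\omega\in\Omega_0$. In this subsection constants may depend on $\omega$ and $M$, but not on $b$.

\begin{definition}\label{def:regular}
Let $Q$ be a cube of size $\lambda\le1$. A jet-valued map $U$ on $Q$, with coefficients $(u,p,A,B)$, is \emph{$M$-regular} if
\[
|u|,\ \lambda|p|,\ |A|,\ |B|\le M,\qquad AA^\top\succeq M^{-1}\I,\qquad|A(z)-A(z')|\le M|z-z'|^\eta,
\]
and if for all $\tau\in\cB$ and $|z-z'|\le r\le\lambda$,
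\begin{equation}\label{eq:regular}
r^{|\tau|}\,|U(z')-\Gamma_{z'z}U(z)|_\tau\le M\lambda^\eta(r/\lambda)^{3H_-}.
\end{equation}
For a function $\psi$ on $Q$, let $[\psi]_Q$ be the infimum of the constants $C$ for which there is a function $\psi'$ with
\begin{gather*}
|\psi|\le C,\qquad\lambda^{H_-}|\psi'|\le C,\qquad\lambda^{H_-}|\psi'(z')-\psi'(z)|\le C\big(|z-z'|/\lambda\big)^{H_-},\\
\big|\psi(z')-\psi(z)-\psi'(z)\cdot(W(z')-W(z))\big|\le C\big(|z-z'|/\lambda\big)^{2H_-}.
\end{gather*}
\end{definition}

Thus $[\psi]_Q$ is a scale-invariant norm on functions controlled by $W$. The choice $\psi'=0$ and the Leibniz rule give, respectively,
\begin{equation}\label{eq:algebra}
[\psi]_Q\le\sup|\psi|+\lambda\operatorname{Lip}(\psi),\qquad[\psi_1\psi_2]_Q\lesssim[\psi_1]_Q[\psi_2]_Q.
\end{equation}

\begin{lemma}\label{lem:cube}
Let $Q_0\subset[0,1]\times\R^d$ be a cube of size $\lambda$, and let $U$ be $M$-regular on $Q_0$. If $k\in\{0,1\}$ and $\nu:=N\lambda^H\ge1$, then
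\[
\Big|\fint_{Q_0}\nabla^kb_N(u)\,\psi\Big|\lesssim\Lambda_{2M}(b)\,N^{k-\alpha+5\kappa}\,\nu^{-2}\,[\psi]_{Q_0}.
\]
\end{lemma}

\begin{proof}
We normalise $\Lambda_{2M}(b)=[\psi]_{Q_0}=1$ and write $\phi=\nabla^kb_N$. Since $\nu\le N$, the claim is trivial for bounded $N$, so we may take $N$ large.

Split $Q_0$ into cubes of size $r_j=2^{-j}\lambda$, which we call generation $j$. Put $\varsigma_j=2^{-jH}$, so that $Nr_j^H=\nu\varsigma_j$. Let $j_0$ be the first index with $\varsigma_j\le\nu^{-1/3}$, and $j_1$ the first with $\varsigma_j\le\nu^{-1}$. Then $j_0\le j_1\lesssim\log N$, and $r_j$ satisfies \eqref{eq:range} for $j_0\le j\le j_1$. For each cube $Q$ set
\[
\Phi_Q=\Pi_{z_Q}U(z_Q),\qquad\Psi_Q=\psi(z_Q)+\psi'(z_Q)\cdot(W-W(z_Q)).
\]
Let $I_j$ be the mean of $\fint_Q\phi(\Phi_Q)\Psi_Q$ over the cubes of generation $j$.

In generation $j$, the function $\Psi_Q$ is a combination of monomials $P$ with coefficients $O(r_j^{-|P|})$. Moreover $|p|\le M/\lambda\le MN^{1/H}$. So \eqref{eq:Lambda} gives
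\begin{equation}\label{eq:top}
|I_{j_0}|\lesssim N^{k-\alpha+\kappa}(\nu\varsigma_{j_0})^{-3}\lesssim N^{k-\alpha+\kappa}\nu^{-2}.
\end{equation}

Now let $Q$ belong to generation $j\in(j_0,j_1]$, and let $\hat Q$ be its parent. Expand $\Phi_Q-\Phi_{\hat Q}=\sum c_PP$ and $\Psi_Q-\Psi_{\hat Q}=\sum c'_PP$ in monomials based at $z_Q$. By \eqref{eq:exponents} and \eqref{eq:range},
\[
\lambda^\eta(r_j/\lambda)^{3H_-}\le\lambda^H\varsigma_j^3\,r_j^{-3\kappa H}\lesssim N^{3\kappa}\lambda^H\varsigma_j^3,\qquad
(r_j/\lambda)^{2H_-}\lesssim N^{2\kappa}\varsigma_j^2.
\]
Hence Definition \ref{def:regular} yields
\begin{equation}\label{eq:coeffs}
N|c_P|\,r_j^{|P|}\lesssim N^{3\kappa}\nu\varsigma_j^3,\qquad|c'_P|\,r_j^{|P|}\lesssim N^{3\kappa}\varsigma_j^2.
\end{equation}
We use the identity
\begin{align*}
\phi(\Phi_Q)\Psi_Q-\phi(\Phi_{\hat Q})\Psi_{\hat Q}
&=\phi(\Phi_{\hat Q})(\Psi_Q-\Psi_{\hat Q})\\
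&\quad+\int_0^1\nabla\phi\big(\vartheta\Phi_Q+(1-\vartheta)\Phi_{\hat Q}\big)\,d\vartheta\,(\Phi_Q-\Phi_{\hat Q})\Psi_Q.
\end{align*}
Each argument of $\phi$ or $\nabla\phi$ on the right is $\Pi_{z_Q}\sfa$, where $\sfa$ is a convex combination of $U(z_Q)$ and $\Gamma_{z_Qz_{\hat Q}}U(z_{\hat Q})$. The $A$-components of these two jets differ by $O(r_j^\eta)$, which is small for large $N$ by \eqref{eq:range}. So $\sfa$ satisfies \eqref{eq:params} with $2M$ in place of $M$. The remaining factors are combinations of monomials. From \eqref{eq:Lambda} and \eqref{eq:coeffs} we get
\begin{equation}\label{eq:middle}
|I_j-I_{j-1}|\lesssim N^{k-\alpha+4\kappa}(\nu\varsigma_j)^{-3}\big(\nu\varsigma_j^3+\varsigma_j^2\big)\lesssim N^{k-\alpha+4\kappa}\nu^{-2},
\end{equation}
where we used $\varsigma_j\gtrsim\nu^{-1}$.

Finally, on a cube $Q$ of generation $j_1$, the bounds in \eqref{eq:coeffs} also hold for $N|u-\Phi_Q|$ and $|\psi-\Psi_Q|$, for the same reason. Estimating pointwise,
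\begin{equation}\label{eq:bottom}
\Big|\fint_{Q_0}\phi(u)\psi-I_{j_1}\Big|\lesssim N^{k-\alpha+3\kappa}\big(\nu\varsigma_{j_1}^3+\varsigma_{j_1}^2\big)\lesssim N^{k-\alpha+3\kappa}\nu^{-2}.
\end{equation}
Add \eqref{eq:top}, \eqref{eq:middle}, and \eqref{eq:bottom}, and use $\log N\lesssim N^\kappa$.
\end{proof}

The gain $\nu^{-2}$ is the source of the condition $\alpha>-1$: it makes the series $\sum_N\nabla b_N(u)$ converge.

\begin{corollary}\label{cor:slab}
Let $U$ be $M$-regular on every interior cube of a slab $S$. Let $\lambda\le1$. Let $\psi$ be supported in a ball of radius $2\lambda$, with $[\psi]_Q\le1$ for every interior cube $Q$ of size at most $\lambda$. Then for $k\in\{0,1\}$ and all $N$,
\[
\Big|\int_S\nabla^kb_N(u)\,\psi\Big|\lesssim\Lambda_{2M}(b)\,N^{-\kappa}\,T^{\kappa H/2}\,\lambda^{d+2-(k+1)\eta}.
\]
\end{corollary}

\begin{proof}
Put $\beta=k-\alpha+6\kappa$. By \eqref{eq:exponents} we have $0<\beta<2$ and $H\beta+\kappa H\le(k+1)\eta$. On an interior cube $Q$ of size $r\le\lambda$,
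\[
\Big|\fint_Q\nabla^kb_N(u)\psi\Big|\lesssim\Lambda_{2M}(b)\,N^{k-\alpha+5\kappa}(Nr^H)^{-\beta}=\Lambda_{2M}(b)\,N^{-\kappa}r^{-H\beta}.
\]
This follows from Lemma \ref{lem:cube} if $Nr^H\ge1$, and from the pointwise bound otherwise.

Consider the dyadic grids anchored at $(s_0,0)$. Their maximal interior cubes of size at most $\lambda$ partition $S$ up to a null set, and all have size $r\le\sqrt T$. If $r\le\lambda/2$, the parent of such a cube is not interior, so the cube lies within time $8r^2$ of one end of $S$. Thus, for every $r$, the cubes of size $r$ that meet the support of $\psi$ have total volume $O(r^2\lambda^d)$. The claim follows from
\[
\sum_{r\le\lambda\wedge\sqrt T}\lambda^dr^{2-H\beta}\lesssim\lambda^d\big(\lambda\wedge\sqrt T\big)^{2-H\beta}\le T^{\kappa H/2}\lambda^{d+2-(k+1)\eta}.\qedhere
\]
\end{proof}

\section{The singular equation}\label{sec:equation}

Let $\widehat\Omega$ be the set of $\omega\in\Omega_0$ for which $\Lambda_M(b)<\infty$ for all $M\in\N$. It has full probability by Corollary \ref{cor:Lambda}. Throughout the section we fix $\omega\in\widehat\Omega$, a lift $Z$ of $\xi(\omega)$, coefficients $f$ and $\sigma$, and a number $R$. Constants may depend on these, but not on $s_0$ or $T$.

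\subsection{A priori bound}

\begin{lemma}\label{lem:apriori}
Let $U\in\cD^{\gamma,\eta}(S)$ solve \eqref{eq:forced} for some $\rho$ and $u_0$. There is $M$, depending only on a bound for $\vn{U}$, such that the truncation of $U$ to degrees below $3H_-$ is $M$-regular on all interior cubes. The series $\sum_N\sG(\bone_Sb_N(u))$ converges in $\cC^\gamma$, and
\begin{equation}\label{eq:apriori}
\Big\|\sum_N\sG\big(\bone_Sb_N(u)\big)\Big\|_{\cC^\gamma}\lesssim\Lambda_{2M}(b)\,T^{\kappa H/2},
\end{equation}
with a constant depending on the same bound.

If $\bar U$ is a second such solution and $\sup|u-\bar u|$ is small enough, depending only on bounds for $\vn U$ and $\vn{\bar U}$, then the regularity statement holds for all convex combinations of $U$ and $\bar U$.
\end{lemma}

\begin{proof}
The difference $U-\cI F(U)$ is a polynomial in the degrees below $\gamma$. A symbol of $F(U)$ with $j\ge1$ noises has degree $jH_--2+i$ for an integer $i\ge0$. Since $3H_-<1+H_-$, the only such symbols of degree below $3H_--2$ are $\Xi_j$, $\Xi_i\cI(\Xi_j)$, and $\cI_k(\Xi_i)\cI_l(\Xi_j)$. So the truncation of $U$ is a jet, with $p=0$ if $3H_-<1$. Reading off coefficients, $A=\sigma(u)$ and $B$ is a smooth function of $u$.

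The bounds on $u,p,A,B$ now follow from \eqref{eq:weighted} and $\mathbf A_{\mathrm{coeff}}$. By \eqref{eq:weighted}, a discarded symbol $\tau'$ contributes $O(\lambda^\eta(r/\lambda)^{|\tau'|})$ to the left-hand side of \eqref{eq:regular}, and the remainder of $U$ contributes $O(\lambda^\eta(r/\lambda)^\gamma)$. Both exponents are at least $3H_-$, so \eqref{eq:regular} holds. For convex combinations only the lower bound on $AA^\top$ needs checking, and it holds when $\sigma(u)-\sigma(\bar u)$ is small.

By \eqref{eq:algebra}, Corollary \ref{cor:slab} with $k=0$ applies to multiples of $\lambda^{d+2}\varphi_z^\lambda$. It gives
\[
\|\bone_Sb_N(u)\|_{\cC^{-\eta}}\lesssim\Lambda_{2M}(b)N^{-\kappa}T^{\kappa H/2}.
\]
Since $\gamma=2-\eta$, we conclude by Proposition \ref{prop:young}(b).
\end{proof}

\subsection{Stability}

The difference of two drift contributions will only be controlled in $\cC^{2-2\eta}$. This is not enough to multiply it by $\xi$, so we include the missing products in the norm. Let $\sfT_z\rho$ be the first order spatial Taylor polynomial of $\rho$ at $z$. For $\rho\in\cC^{\gamma'}$ with $\gamma'\in(2-H_-,2)$, set
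\begin{align*}
\|\rho\|_*=\|\rho\|_{\cC^{2-2\eta}}
&+\sup\lambda^{2\eta-H_-}\big|\big\langle\xi_j\,(\rho-\sfT_z\rho),\varphi_z^\lambda\big\rangle\big|\\
&+\sup\lambda^{2\eta-H_-}\big|\big\langle\partial_kV_j\,(\partial_i\rho-\partial_i\rho(z)),\varphi_z^\lambda\big\rangle\big|,
\end{align*}
where the suprema are over $z,\lambda,\varphi$ and the indices. The products are Young products. By Proposition \ref{prop:young}(a), both pairings are $O(\lambda^{\gamma'+H_--2}\|\rho\|_{\cC^{\gamma'}})$. Since $H_--2\eta<0$, we have
\begin{equation}\label{eq:star}
\|\rho\|_*\lesssim\|\rho\|_{\cC^{\gamma'}}.
\end{equation}
The next lemma shows that testing against controlled functions is enough to bound this norm.

\begin{lemma}\label{lem:products}
Let $g$ be a bounded function supported in a slab. Suppose that
\[
\Big|\int g\psi\Big|\le\lambda^{d+2-2\eta}
\]
whenever $\lambda\le1$ and $\psi$ is supported in a ball of radius $2\lambda$, with $[\psi]_Q\le1$ for all cubes $Q$ of size at most $\lambda$. Then $\|\sG g\|_*\lesssim1$.
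\end{lemma}

\begin{proof}
By \eqref{eq:algebra} we have $\|g\|_{\cC^{-2\eta}}\lesssim1$, so $\rho=\sG g$ satisfies $\|\rho\|_{\cC^{2-2\eta}}\lesssim1$.

Fix a triple $(\zeta,L,a)$ from \eqref{eq:triples}. Let $\rho^\circ=\rho$ if $a=2$, and $\rho^\circ=\partial_i\rho$ if $a=1$. In this proof $\sfT_z$ denotes the Taylor polynomial of degree $a-1$. We have to show
\begin{equation}\label{eq:goal}
\big|\big\langle\zeta\,(\rho^\circ-\sfT_z\rho^\circ),\varphi_z^\lambda\big\rangle\big|\lesssim\lambda^{H_--2\eta}.
\end{equation}

Write $\rho^\circ=\rho_<+\rho_>$ with $\rho_<=\sum_{\mu\le\lambda}L_\mu*g$. We have $|\partial^kL_\mu*g|\lesssim\mu^{a-2\eta-|k|}$, and $\rho^\circ-L*g$ has bounded derivatives. As $0<2\eta<1$, it follows that
\[
|\partial^k\rho_<|\lesssim\lambda^{a-2\eta-|k|}\quad\text{for }|k|<a,\qquad
|\partial^k\rho_>|\lesssim\lambda^{a-2\eta-|k|}\quad\text{for }a\le|k|\le4.
\]
So $(\rho_>-\sfT_z\rho_>-\sfT_z\rho_<)\varphi_z^\lambda$ is $O(\lambda^{a-2\eta})$ times a test function at scale $\lambda$. Its pairing with $\zeta\in\cC^{H_--a}$ obeys \eqref{eq:goal}.

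It remains to treat $\langle\zeta\rho_<,\varphi_z^\lambda\rangle$. Since $g$ is bounded, the series defining $\rho_<$ converges in $\cC^{a-\eta}$, where the Young product with $\zeta$ is continuous. With $\bar\varphi=\lambda^{d+2}\varphi_z^\lambda$ we therefore have
\[
\langle\zeta\rho_<,\varphi_z^\lambda\rangle=\lambda^{H_--d-2}\int g\psi,\qquad
\psi(v)=\lambda^{-H_-}\sum_{\mu\le\lambda}\big\langle\zeta,\bar\varphi\,L_\mu(\cdot-v)\big\rangle .
\]
The function $\psi$ is supported in a ball of radius $2\lambda$. So \eqref{eq:goal} follows once $[\psi]_Q\lesssim1$ for all cubes of size at most $\lambda$.

Let $W_<$ be the part of the sum \eqref{eq:W} with $\mu\le\lambda$. Then
\[
\psi=\bar\varphi\,\lambda^{-H_-}W_<+\lambda^{-H_-}E,\qquad
E(v)=\sum_{\mu\le\lambda}\big\langle\zeta,(\bar\varphi-\bar\varphi(v))L_\mu(\cdot-v)\big\rangle.
\]
The $\mu$-th term of $E$ is $O(\mu^{1+H_-}/\lambda)$ and has Lipschitz constant $O(\mu^{H_-}/\lambda)$. Hence $\lambda^{-H_-}E$ is bounded and has Lipschitz constant $O(1/\lambda)$, and the same is true of $\bar\varphi$. Next, $|W_<|\lesssim\lambda^{H_-}$, and $W^{\zeta,L}-W_<$ has Lipschitz constant $O(\lambda^{H_--1})$. So $[\lambda^{-H_-}W_<]_Q\lesssim1$, with the constant derivative $\lambda^{-H_-}$ in the direction $W^{\zeta,L}$. Now apply \eqref{eq:algebra}.
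\end{proof}

Let $\bB$ be the set of $\rho$ that vanish for $t\le s_0$ and satisfy $\|\rho\|_{\cC^\gamma}\le1$. It is compact in $\cC^{\gamma'}$ for $\gamma'\in(2-H_-,\gamma)$. By \eqref{eq:star} it is compact, and so complete, for $\|\cdot\|_*$.

\begin{lemma}\label{lem:stability}
There is $T_0>0$ with the following property. If $T\le T_0$, $\rho\in\bB$, and $\|u_0\|_{\cC^\eta}\le R$, then \eqref{eq:forced} has a unique solution $U$ on $S$, and $\vn U\lesssim1$. If $\bar U$ corresponds to another such pair $(\bar\rho,\bar u_0)$, then for all interior cubes $Q$,
\begin{equation}\label{eq:stability}
\|u-\bar u\|_{\cC^\eta(S)}+[u-\bar u]_Q\lesssim\|u_0-\bar u_0\|_{\cC^\eta}+\|\rho-\bar\rho\|_*.
\end{equation}
\end{lemma}

\begin{proof}
The first statement is Proposition \ref{prop:fixed}. To prove \eqref{eq:stability}, we make $\rho$ part of the model.

\emph{Step 1: the extended structure.}
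For each of the $n$ components of $\rho$, adjoin to $\sT$ the symbols
\[
Y,\qquad Y_i=\sD_iY,\qquad Y\Xi_j,\qquad Y_i\,\cI_k(\Xi_j),
\]
of degrees $2-2\eta$, $1-2\eta$, $H_--2\eta$, and $H_--2\eta$. We omit the component index. Enlarge the structure group by the maps $Y\mapsto Y+c\bone+\sum_ic_iX_i$, $Y_i\mapsto Y_i+c_i\bone$, acting multiplicatively on the last two symbols.

No other products are needed. In a smooth function of $U+Y$, any further product containing $Y$ has degree at least $2-2\eta+H_->\gamma$. In $F(U+Y)$, every term containing a new symbol, other than $Y\Xi_j$ and $Y_i\cI_k(\Xi_j)$, has degree at least $2H_--2\eta=2\kappa H$. This exceeds the truncation level $\kappa H$. We set all these further products to zero. The products in $F$ then commute with the structure group up to the required degrees.

Extend $Z$ to a model $Z^\rho$ by
\begin{gather*}
\Pi_zY=\rho-\sfT_z\rho,\qquad\Pi_zY_i=\partial_i\rho-\partial_i\rho(z),\\
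\Pi_z(Y\Xi_j)=\xi_j\,\Pi_zY,\qquad\Pi_z\big(Y_i\cI_k(\Xi_j)\big)=\partial_kV_j\,\Pi_zY_i,\\
\Gamma_{zz'}Y=Y+\cL\rho(z)-\Gamma_{zz'}\cL\rho(z').
\end{gather*}
The algebraic identities of a model are immediate. The new entries are linear in $\rho$, and the analytic bounds on them are precisely the terms of $\|\rho\|_*$.

Finally, adjoin the integrals of $Y\Xi_j$ and $Y_i\cI_k(\Xi_j)$ by Proposition \ref{prop:extension}. Their degree $2+H_--2\eta$ lies in $(\gamma,2)$, so they do not appear in solutions. The models $Z^\rho$, $\rho\in\bB$, are bounded, and
\begin{equation}\label{eq:models}
\vn{Z^\rho;Z^{\bar\rho}}\lesssim\|\rho-\bar\rho\|_*.
\end{equation}

\emph{Step 2: the extended equation.}
Put $v^\rho=\cL\rho+Y$. By construction $\Gamma_{zz'}v^\rho(z')=v^\rho(z)$. So the norm of $v^\rho$ involves only its pointwise coefficients, and
\begin{equation}\label{eq:v}
\vn{v^\rho;v^{\bar\rho}}\lesssim\|\rho-\bar\rho\|_{\cC^{2-2\eta}}.
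\end{equation}
Also, $U^+:=U+Y=(U-\cL\rho)+v^\rho$ belongs to $\cD^{\gamma,\eta}(S)$ for the model $Z^\rho$. We claim that
\begin{equation}\label{eq:extended}
U^+=\cP\big(\bone_+F(U^+)\big)+v^\rho+\cL e^{(t-s_0)\Delta}u_0.
\end{equation}

The difference $F(U^+)-F(U)$ is a combination of $Y\Xi_j$ and $Y_i\cI_k(\Xi_j)$ with locally bounded coefficients. Since $\rho\in\cC^\gamma$, Proposition \ref{prop:young}(a) shows that $\Pi_z$ of these symbols, tested against $\varphi_z^\lambda$, is $O(\lambda^{\kappa H})$. By uniqueness of the reconstruction, $\cR\bone_+F(U^+)=\cR\bone_+F(U)$ away from $\{t=s_0\}$. Both distributions have regularity above $-2$, so they agree across this hyperplane as well \cite[Prop.~6.9]{Hai14}.

The new symbols in $F(U^+)$ have degree above $-1$, and their integrals have degree above $\gamma$. By the description of $\cP$ in Appendix \ref{app}, $\cP\bone_+F(U^+)$ and $\cP\bone_+F(U)$ therefore agree below degree $\gamma$. This proves \eqref{eq:extended}.

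\emph{Step 3: conclusion.}
Decrease $T_0$ so that Proposition \ref{prop:fixed} applies to \eqref{eq:extended}. Let $\delta$ be the right-hand side of \eqref{eq:stability}. By \eqref{eq:models} and \eqref{eq:v} we get $\vn{U^+;\bar U^+}\lesssim\delta$. Now $U^+-v^\rho=U-\cL\rho$ takes values in the original structure, where the two models agree. Hence
\[
\vn{(U-\cL\rho)-(\bar U-\cL\bar\rho)}\lesssim\delta.
\]
Truncate this modelled distribution below degree $2H_-$, which leaves only $\bone$ and the $\cI(\Xi_j)$. By \eqref{eq:weighted} we obtain \eqref{eq:stability} for $(u-\rho)-(\bar u-\bar\rho)$, with derivative $\sigma(u)-\sigma(\bar u)$ in the direction $V$. Since $2-2\eta>1$, the function $\rho-\bar\rho$ has supremum norm and Lipschitz constant $O(\delta)$. Adding it back finishes the proof.
\end{proof}

\subsection{Existence and the semiflow}

For $T\le T_0$, $\rho\in\bB$, and $\|u_0\|_{\cC^\eta}\le R$, let $U$ solve \eqref{eq:forced} and put
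\[
\cM(u_0,\rho)=\sum_N\sG\big(\bone_Sb_N(u)\big).
\]
A fixed point of $\cM(u_0,\cdot)$ yields a solution of \eqref{eq:main}.

\begin{lemma}\label{lem:contraction}
There are $T_1,\eps_0>0$ such that, for all $T\le T_1$, the map $\cM$ takes values in $\bB$, and
\begin{equation}\label{eq:contraction}
\|\cM(u_0,\rho)-\cM(\bar u_0,\bar\rho)\|_*\le\tfrac12\big(\|u_0-\bar u_0\|_{\cC^\eta}+\|\rho-\bar\rho\|_*\big)
\end{equation}
whenever $\sup|u_0-\bar u_0|\le\eps_0$. The time $T_1$ depends on $b$ only through a bound on $\Lambda_{2M}(b)$, for one value of $M$ that does not depend on $b$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:apriori}. Let $w=u-\bar u$, and let $\delta$ be the bracket in \eqref{eq:contraction}. The solutions are bounded in $\cC^\eta(S)$, so $\sup|w|\le\eps_0+CT^{\eta/2}$. For small $\eps_0$ and $T$, Lemma \ref{lem:apriori} shows that the truncations of all convex combinations of $U$ and $\bar U$ are $M$-regular on interior cubes. Write
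\[
g_N:=\bone_S\big(b_N(u)-b_N(\bar u)\big)=\bone_S\int_0^1\nabla b_N\big(\vartheta u+(1-\vartheta)\bar u\big)\,w\,d\vartheta.
\]

Let $\psi$ and $\lambda$ be as in Lemma \ref{lem:products}. By \eqref{eq:algebra} and \eqref{eq:stability}, we have $[w\psi]_Q\lesssim\delta$ on interior cubes of size at most $\lambda$. Corollary \ref{cor:slab} with $k=1$, applied to the function $w\psi$, gives
\[
\Big|\int g_N\psi\Big|\lesssim\Lambda_{2M}(b)\,N^{-\kappa}\,T^{\kappa H/2}\,\delta\,\lambda^{d+2-2\eta}.
\]
Lemma \ref{lem:products} turns this into
\[
\|\sG g_N\|_*\lesssim\Lambda_{2M}(b)\,N^{-\kappa}\,T^{\kappa H/2}\,\delta.
\]
The series $\sum_N\sG g_N$ converges in $\cC^\gamma$, hence for $\|\cdot\|_*$, to $\cM(u_0,\rho)-\cM(\bar u_0,\bar\rho)$. Sum over $N$ and take $T$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(i)]
By Lemma \ref{lem:contraction}, $\cM(u_0,\cdot)$ is a contraction of the complete space $(\bB,\|\cdot\|_*)$. Its fixed point $\rho$ gives a solution. If $\sup|u_0-\bar u_0|\le\eps_0$, then \eqref{eq:contraction} gives $\|\rho-\bar\rho\|_*\le\|u_0-\bar u_0\|_{\cC^\eta}$ for the two fixed points, and the Lipschitz bound follows from \eqref{eq:stability}. Otherwise it follows from the boundedness of the solutions.
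\end{proof}

\subsection{Path-by-path uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(ii)]
Let $U$ be any solution on a slab $S$. By Lemma \ref{lem:apriori}, the series in \eqref{eq:drift} converges on every subslab of $S$, and it is additive over adjacent slabs. So by Proposition \ref{prop:restart}, $U$ can be restarted at any time $s_1$ from $u(s_1,\cdot)\in\cC^\eta$. Restarting at the last time up to which two solutions agree, it suffices to prove that two solutions with the same data agree on a short initial slab.

Take $R\ge\|u_0\|_{\cC^\eta}$. Let $S'=(s_0,s_0+T']\times\R^d$ with $T'\le T_1\wedge T$, and put
\[
\rho'=\sum_N\sG\big(\bone_{S'}b_N(u)\big).
\]
Apply \eqref{eq:apriori} on $S'$, with $M$ determined by $\vn U$. It shows that $\rho'\in\bB$ once $T'$ is small. By causality, $\rho'=\rho$ on $S'$. Hence the restriction of $U$ to $S'$ is the solution of \eqref{eq:forced} associated with $\rho'$, and $\rho'$ is a fixed point of $\cM(u_0,\cdot)$ on $S'$.

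For small $T'$ the same holds for a second solution. By Lemma \ref{lem:contraction} the two fixed points are equal, so the two solutions agree on $S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(iii)]
By Corollary \ref{cor:Lambda}, we may shrink $\widehat\Omega$ so that $\sum_j\Lambda_M(b^j-b)<\infty$ for all $M$. Then $\sup_j\Lambda_M(b^j)<\infty$. So (i) and (ii) hold for all $b^j$, with a common $T_1$. Let $\cM^j$ and $\rho^j$ be the corresponding maps and fixed points. Apply \eqref{eq:contraction} to $\cM^j$, and \eqref{eq:apriori} and \eqref{eq:star} to $b^j-b$:
\[
\|\rho^j-\rho\|_*\le\tfrac12\|\rho^j-\rho\|_*+\|(\cM^j-\cM)(u_0,\rho)\|_*\le\tfrac12\|\rho^j-\rho\|_*+C\Lambda_{2M}(b^j-b).
\]
Thus $\|\rho^j-\rho\|_*\to0$, and \eqref{eq:stability} concludes the proof.
\end{proof}

\subsection{Bounded measurable drift}\label{sec:borel}

\begin{proof}[Proof of Theorem \ref{thm:main}\,(iv)]
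By the theorems of Lusin and Tietze, there are open sets $O_j\subset\R^n$ of measure at most $2^{-j}$, and continuous functions $b^j$, such that $b^j=b$ outside $O_j$ and $\sup|b^j|\lesssim\sup|b|$. Choose continuous functions $0\le\phi_{j,i}\uparrow\bone_{O_j}$ as $i\to\infty$. The embedding $L_{n/|\alpha|}(\R^n)\subset\cC^\alpha$ gives
\[
\|b-b^j\|_{\cC^\alpha}+\|\phi_{j,i}\|_{\cC^\alpha}\lesssim2^{-j|\alpha|/n}.
\]
By Corollary \ref{cor:Lambda} and Fatou's lemma, we may shrink $\widehat\Omega$ so that on it
\begin{equation}\label{eq:lusin}
\sum_j\Big(\Lambda_M(b-b^j)+\liminf_{i\to\infty}\Lambda_M(\phi_{j,i})\Big)<\infty\qquad\text{for all }M.
\end{equation}

Let $U$ solve \eqref{eq:forced} for some $\rho\in\cC^\gamma$, and take $M$ from Lemma \ref{lem:apriori}. For a bounded continuous $\phi$, the Littlewood--Paley partial sums converge to $\phi$ boundedly and pointwise. Corollary \ref{cor:slab} with $k=0$, applied to finitely many smooth functions $\psi$, then gives
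\[
\Big|\int_{(s_0,s_0+T]\times\T^d}\phi(u)\Big|\le C\Lambda_{2M}(\phi),
\]
with $C$ independent of $\phi$. By monotone convergence and \eqref{eq:lusin}, the measure of the set $\{u\in O_j\}$ tends to zero. Therefore $b^j(u)\to b(u)$ boundedly and in measure, and so $\sG(\bone_Sb^j(u))\to\sG(\bone_Sb(u))$ uniformly.

On the other hand, \eqref{eq:apriori} applied to $b-b^j$, together with \eqref{eq:lusin}, shows that $\sG(\bone_Sb^j(u))\to\sum_N\sG(\bone_Sb_N(u))$. The two limits are equal, which is the claim.
\end{proof}

\begin{remark}
Path-by-path uniqueness gives a Wong--Zakai theorem with no selection of approximate solutions. Let $b$ be bounded and continuous, and let admissible models $Z^j$ converge to a lift $Z$; for instance, take the renormalised models of mollified noises. Let $U^j$ be \emph{any} solutions for $Z^j$ on a short slab, with common initial condition. The functions $\sG(\bone_Sb(u^j))$ are bounded in $\cC^{\gamma''}$ for every $\gamma''<2$, so they are precompact in $\cC^\gamma$. By Proposition \ref{prop:fixed} and the continuity of $b$, every limit point yields a solution for $Z$. By Theorem \ref{thm:main}(ii), the whole sequence $u^j$ converges uniformly to $u$.
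\end{remark}

\appendix
\section{Technical tools}\label{app}

We collect the results of \cite{Hai14} that are used above. The first is Proposition 4.14 there, together with the classical Schauder estimate.

\begin{proposition}\label{prop:young}
(a) Let $0<\beta<\beta'<2$ with $\beta'\neq1$. The product extends continuously to $\cC^{-\beta}\times\cC^{\beta'}\to\cC^{-\beta}$. If $\sfT_z\rho$ is the Taylor polynomial of degree below $\beta'$, then
\[
|\langle\zeta(\rho-\sfT_z\rho),\varphi_z^\lambda\rangle|\lesssim\lambda^{\beta'-\beta}\|\zeta\|_{\cC^{-\beta}}\|\rho\|_{\cC^{\beta'}}.
\]
(b) If $\beta\in(0,1)$ and $g$ is supported in $[0,1]\times\T^d$, then $\|\sG g\|_{\cC^{2-\beta}}\lesssim\|g\|_{\cC^{-\beta}}$.
\end{proposition}

The operator $\cP$ is defined in \cite[Sections~5 and~7]{Hai14}. It is causal. Below degree $\gamma<2$, one has that $\cP G-\cI G$ is a polynomial. Its coefficient of $X^k$ at $z$, $|k|\le1$, is determined by $\cR G$ and by $\Pi_z$ applied to the components of $G(z)$ of degree at most $|k|-2$.

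\begin{proposition}[{\cite[Theorem~5.14]{Hai14}}]\label{prop:extension}
Suppose that $\cI$ is defined on a subsector of a sector whose non-polynomial symbols have non-integer degrees, and that a model realises $K$ on this subsector. Then the regularity structure, the map $\cI$, and the model can be extended so that $K$ is realised on the whole sector. The extended model is a locally bounded and locally Lipschitz function of the original one.
\end{proposition}

The next statement holds both for $\sT$ and for its extension in Lemma \ref{lem:stability}. In the second case the sector of $\cD^{\gamma,\eta}$ also contains $Y$.

\begin{proposition}[{\cite[Theorem~7.8 and its proof]{Hai14}}]\label{prop:fixed}
For every $R'$ there are $T_0>0$ and $C$ with the following property. If $T\le T_0$, and an admissible model $Z$ and $v\in\cD^{\gamma,\eta}(S)$ have norms at most $R'$, then the equation
\[
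U=\cP\big(\bone_+F(U)\big)+v
\]
has a unique solution in $\cD^{\gamma,\eta}(S)$, and $\vn U\le C$. For two such sets of data,
\[
\vn{U;\bar U}\le C\big(\vn{v;\bar v}+\vn{Z;\bar Z}\big).
\]
\end{proposition}

Let us check the hypotheses of the cited theorem. By \cite[Props.~6.12, 6.13, and~6.15]{Hai14} and \cite[Prop.~3.11]{HP15}, the map $F$ is locally Lipschitz, jointly with the model, from $\cD^{\gamma,\eta}$ to $\cD^{\kappa H,\,2\eta-2}$. Its values lie in a sector of regularity $H_--2$. The required inequalities are
\[
0<\kappa H\le\gamma<\kappa H+2,\qquad0<\eta<2\eta\wedge H_-,
\]
and they hold by \eqref{eq:exponents}. The proposition applies to \eqref{eq:forced} because $\vn{\cL\rho}\lesssim\|\rho\|_{\cC^\gamma}$ and, by \cite[Lemma~7.5]{Hai14}, $\vn{\cL e^{(t-s_0)\Delta}u_0}\lesssim\|u_0\|_{\cC^\eta}$.

The last statement is \cite[Prop.~7.11]{Hai14}. The additional polynomial term $\cL\rho$ is handled by the semigroup property of the heat kernel.

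\begin{proposition}\label{prop:restart}
Let $U$ solve \eqref{eq:forced} on $S$, and let $s_0<s_1<s_0+T$. Then its restriction to $\{t>s_1\}$ solves \eqref{eq:forced} with initial time $s_1$, initial condition $u(s_1,\cdot)$, and drift contribution $\rho-e^{(t-s_1)\Delta}\rho(s_1,\cdot)$. Conversely, solutions on overlapping slabs that are related in this way can be concatenated.
\end{proposition}

\end{document}
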